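# Abelian Hadamard difference sets with arbitrary square-free part

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Hadamard difference set has parameters $(4N^2,2N^2-N,N^2-N)$. In the previously known abelian examples, every prime $p\ge5$ divides $N$ to an even power. We show that this restriction is not necessary. For every odd prime power $q$, the group $\mathbb Z_2^{2a}\times\mathbb F_q^6$ contains a Hadamard difference set as soon as $2^a$ exceeds a fixed polynomial in $q$. Consequently, if $u$ is odd and no prime $p\ge5$ divides $u$ exactly once, then $N=2^au$ occurs for all large $a$. Two steps of the construction resemble the lifting and recursion that Li and Pott introduced for formally dual pairs.

## 1. Introduction

A $(v,k,\lambda)$ difference set is a $k$-subset $D$ of a group of order $v$ such that every nonidentity element is a difference of two elements of $D$ in exactly $\lambda$ ways. It is a *Hadamard difference set* (HDS) if
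$$(v,k,\lambda)=(4N^2,\;2N^2-N,\;N^2-N).$$
A central problem about difference sets is to determine the values of $N$ for which an abelian HDS exists; see [2, Chapter VI, §12].

### Previous results

Examples with $N=2^a3^b$ are due to Menon and Turyn [19]; see also [1, 9]. Xia [22] obtained $N=p^2$ for primes $p\equiv3\pmod4$. Building on work of Wilson and Xiang [21], Chen [3] extended this to all odd primes in 1997. Together with Turyn's composition theorem, these results give the following.

**Theorem A** ([3, 19, 21, 22]). *Let $b\ge0$, and let $p_1,\dots,p_s$ be odd primes, not necessarily distinct. Then $\mathbb Z_2^2\times\mathbb Z_3^{2b}\times\mathbb Z_{p_1}^4\times\dots\times\mathbb Z_{p_s}^4$ contains an HDS.*

Taking direct products gives an abelian HDS whenever
$$N=2^a3^bw^2,\tag{1}$$
that is, whenever the square-free part of $N$ divides $6$. Later constructions include [14, 16], but to my knowledge no abelian HDS outside (1) has been found. The recent new families of abelian difference sets in [7] do not have Hadamard parameters. This leaves the following question.

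> Can a prime $p\ge5$ divide the parameter $N$ of an abelian Hadamard difference set to an odd power?

The previous results on this question are negative.

- There is no abelian HDS with $N=p$ for a prime $p\ge5$ (McFarland [12]).
- If an abelian HDS satisfies $D=-D$, then (1) holds (McFarland [13]).
- There is no HDS in $\mathbb Z_2^2\times P$ if $P$ is abelian of order $p^{2\alpha}$, with $\alpha$ odd and $p\equiv1\pmod4$ prime (Ray-Chaudhuri and Xiang [15]).

For nonabelian groups, Smith [18] found an example with $N=5$. Schmidt [17] recently completed the proof that no group contains an HDS with $N=p$ for a prime $p\equiv3\pmod4$, $p\ge7$.

### New results

We answer the question affirmatively for every prime.

**Theorem 1.** *There is an absolute constant $c_0$ with the following property. Let $q_1,\dots,q_t\le Q$ be odd prime powers, not necessarily distinct, and let $2^a\ge c_0Q^{80}$. Let $E$ be an abelian group of order $4^a$ with a subgroup isomorphic to $\mathbb Z_2^a$. Then*
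$$E\times\mathbb F_{q_1}^6\times\dots\times\mathbb F_{q_t}^6$$
*contains an HDS, with $N=2^{a-1}(q_1\cdots q_t)^3$.*

The bound on $a$ does not depend on $t$.

**Corollary 2.** *Let $u$ be an odd positive integer that no prime $p\ge5$ divides exactly once. Let $Q\ge3$ be an upper bound for the primes dividing $u$ to an odd power. Whenever $2^a\ge c_0Q^{80}$, there is an abelian HDS with $N=2^au$.*

*In particular, every square-free positive integer is the square-free part of $N$ for some abelian HDS.*

Some lower bound on $a$ is necessary in Theorem 1. By [15], the group $\mathbb Z_2^2\times\mathbb F_p^6$ has no HDS when $p\equiv1\pmod4$. We have not tried to optimize the exponent $80$. Our results do not cover the case in which a prime $p\ge5$ divides $N$ exactly once.

### Method

Li and Pott [10] construct formally dual pairs in $\mathbb Z_2\times G$ by cutting a subset of $G$ into pieces and placing the pieces on the two layers. The characters of $\mathbb Z_2$ turn the required identity into separate conditions on the pieces. They then combine two such lifts while keeping a single copy of $\mathbb Z_2$.

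In Section 2 we carry out two similar steps, with $2^a$ layers and signed pieces. The problem becomes that of finding a collection of functions on $\mathbb F_q^6$ which can be grouped in two ways. In the first grouping, their supports must partition the group. In the second, the supports of their Fourier transforms must partition the dual group.

Section 3 constructs partitions of each kind. Section 4 shows that the two kinds can be matched exactly for every sufficiently large number of layers. Apart from the absolute value of a quadratic Gauss sum, the proof of Theorem 1 is self-contained.

## 2. Lifting and recursion

Let $H$ be a finite abelian group with character group $\widehat H$. For $f:H\to\mathbb C$, put
$$\hat f(\chi)=\sum_{x\in H}f(x)\chi(x).$$
The *spectrum* of $f$ is the support of $\hat f$. Call $f$ *perfect* if it takes values in $\{\pm1\}$ and $|\hat f(\chi)|^2=|H|$ for all $\chi$. A tensor product of perfect functions is perfect.

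A group $G$ of order $4N^2$ contains an HDS if and only if it carries a perfect function. To see this, let $f$ equal $-1$ on a set $D$ and $1$ elsewhere. Then
$$\sum_x f(x)f(x+g)=4N^2-4\bigl(|D|-|D\cap(D+g)|\bigr),$$
and $f$ is perfect exactly when this vanishes for all $g\ne0$. A perfect $f$ has sum $\pm2N$, so after replacing $f$ by $-f$ if necessary we have $|D|=2N^2-N$.

**Definition.** A *tile* on $H$ is a function $\varphi:H\to\{0,1,-1\}$ such that $|\hat\varphi(\chi)|^2\in\{0,|H|\}$ for every $\chi$. An *$n$-square* over $H$ is an $n\times n$ matrix $(\varphi_{ij})$ of tiles such that:

1. in each row, the supports of the entries partition $H$;
2. in each column, the spectra of the entries partition $\widehat H$.

Zero entries are allowed. A sum of tiles with pairwise disjoint supports and pairwise disjoint spectra is again a tile.

**Lemma 3 (lifting).** *Suppose $H$ has an $n$-square with $n=2^a$. Let $E$ be an abelian group of order $n^2$ with a subgroup $K\cong\mathbb Z_2^a$. Then $E\times H$ carries a perfect function.*

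*Proof.* Let $g_1,\dots,g_n$ represent the cosets of $K$ in $E$. Let $\kappa_1,\dots,\kappa_n$ be the characters of $K$, all of which take values in $\{\pm1\}$. Define
$$F(g_i+k,\,x)=\sum_{j=1}^n\kappa_j(k)\,\varphi_{ij}(x)\qquad(k\in K,\ x\in H).$$
By the row condition exactly one summand is nonzero, so $F$ takes values in $\{\pm1\}$.

Let $(\theta,\chi)$ be a character of $E\times H$, and let $j$ be the index with $\theta|_K=\kappa_j$. Orthogonality on $K$ gives
$$\hat F(\theta,\chi)=n\sum_{i=1}^n\theta(g_i)\,\hat\varphi_{ij}(\chi).$$
By the column condition exactly one summand is nonzero. Hence $|\hat F(\theta,\chi)|^2=n^2|H|$. ∎

**Lemma 4 (recursion).** *If $H$ and $H'$ have $n$-squares, then so does $H\times H'$.*

*Proof.* Given $n$-squares $(\varphi_{ij})$ and $(\varphi'_{jk})$, put
$$\Phi_{ik}=\sum_{j=1}^n\varphi_{ij}\otimes\varphi'_{jk}.$$
Each summand is a tile on $H\times H'$.

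Fix $i$ and a point $(x,x')$. There is a unique $j$ with $\varphi_{ij}(x)\ne0$, and then a unique $k$ with $\varphi'_{jk}(x')\ne0$. So the supports of all the summands in row $i$ partition $H\times H'$.

Fix $k$ and a character $(\chi,\chi')$. There is a unique $j$ with $\hat\varphi'_{jk}(\chi')\ne0$, and then a unique $i$ with $\hat\varphi_{ij}(\chi)\ne0$. So the spectra of all the summands in column $k$ partition the dual group.

It follows that each $\Phi_{ik}$ is a tile and that $(\Phi_{ik})$ is an $n$-square. ∎

Li and Pott's recursion uses the rule
$$S''_0=(S_{10}\times S_{20})\cup(S_{11}\times S_{21}),\qquad S''_1=(S_{10}\times S_{21})\cup(S_{11}\times S_{20}).$$
This is the matrix product of Lemma 4 for $2\times2$ circulant matrices. Both lemmas also have classical relatives. Lemma 3 is close to the constructions of McFarland [11] and Dillon [6] and to the building sets of Davis and Jedwab [5]. For $n=2$, Lemma 4 is a form of Turyn's composition [19].

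The main work is to prove the following.

**Theorem 5.** *There is an absolute constant $c_0$ such that, for every odd prime power $q$ and every integer $n\ge c_0q^{80}$, the additive group of $\mathbb F_q^6$ has an $n$-square.*

## 3. Rows and columns over $\mathbb F_q^6$

Fix an odd prime power $q$, and put $h=q(q+1)/2$. Let $\psi$ be a nontrivial additive character of $\mathbb F_q$. Let $\eta$ be the quadratic character, with $\eta(0)=0$. We use the standard facts
$$\sum_s\eta(s)=0,\qquad \Bigl|\sum_s\eta(s)\psi(\alpha s)\Bigr|=\Bigl|\sum_t\psi(\alpha t^2+\beta t)\Bigr|=\sqrt q\quad(\alpha\ne0).\tag{2}$$

Let $V=\mathbb F_q^6$. Identify its character group with the dual space $V^*$ by letting $\xi$ correspond to $x\mapsto\psi(\xi(x))$. The nonzero Fourier coefficients of a tile on $V$ have modulus $q^3$. A *$d$-space* means a $d$-dimensional linear subspace.

### 3.1 Symbols

We record spectra by formal symbols of three kinds.

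| Kind | Symbol | Data in $V^*$ | Underlying set |
|---|---|---|---|
| flat | $[A]$ | a 3-space $A$ | $A$ |
| cross | $[A,B]=[B,A]$ | 3-spaces with $\dim(A\cap B)=2$ | $(A\cup B)\setminus(A\cap B)$ |
| slab | $[Y;A]$ | a 4-space $Y$ and a 3-space $A\subset Y$ | $Y\setminus A$ |

The *core* of the cross $[A,B]$ is the 2-space $A\cap B$. Let $\mathcal M$ be the free abelian group on all the symbols. The group $\Gamma=\mathrm{GL}(V)$ acts on $\mathcal M$, and it is transitive on the symbols of each kind.

### 3.2 Rows

Choose a decomposition $V=U\oplus W$ with $\dim U=4$, and a basis $e_1,e_2,e_3,e_4$ of $U$. Let $Y\subset V^*$ be the annihilator of $W$. Restriction identifies $Y$ with $U^*$. For a subspace $L\subset U$, write
$$L^0=\{\xi\in Y:\ \xi|_L=0\},$$
so that $\dim L^0=4-\dim L$.

For $c\in\mathbb F_q$, let $\Pi_c=\langle e_1+ce_3,\ e_4\rangle$. This 2-space contains $q+1$ one-dimensional subspaces, an even number. Choose a partition $\mathcal P_c$ of them into pairs.

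A *row* is an element of $\mathcal M$ of the form
$$R=[\langle e_2\rangle^0]\;+\;q^2\,[Y;\langle e_3\rangle^0]\;+\;\sum_{c\in\mathbb F_q}\ \sum_{\{L,L'\}\in\mathcal P_c}[L^0,L'^0],\tag{3}$$
for some such choices. Counted with multiplicity, it has one flat, $q^2$ slabs and $h$ crosses. The $(q+1)/2$ crosses coming from $\mathcal P_c$ have core $\Pi_c^0$.

**Lemma 6.** *To each occurrence of a symbol in a row one can assign a tile on $V$ whose spectrum is the underlying set of that symbol, in such a way that the supports of these tiles partition $V$.*

*Proof.* Extend functions on $U$ to $V$ by making them constant on cosets of $W$. The transform of the extension of $f$ vanishes off $Y$ and equals $q^2\hat f$ on $Y=U^*$. It therefore suffices to find $\{0,\pm1\}$-valued functions on $U$ that have the required spectra, have supports partitioning $U$, and have all nonzero Fourier coefficients of modulus $q$.

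Write $x=\sum x_ie_i$ and $\xi_i=\xi(e_i)$. Consider the quadric
$$\mathcal Q=\{x\in U:\ x_3=x_1x_2\}.$$

*The complement of $\mathcal Q$.* For $b,d\in\mathbb F_q$, define
$$f_{b,d}(x)=\begin{cases}\eta(x_3-x_1x_2)&\text{if }x_1-x_2=b\text{ and }x_4=d,\\0&\text{otherwise.}\end{cases}$$
The supports of these $q^2$ functions partition $U\setminus\mathcal Q$. Substituting $x_2=t$, $x_1=t+b$ and $x_3=s+t(t+b)$ gives
$$\hat f_{b,d}(\xi)=\psi(b\xi_1+d\xi_4)\Bigl(\sum_s\eta(s)\psi(\xi_3s)\Bigr)\Bigl(\sum_t\psi\bigl(\xi_3t^2+(\xi_1+\xi_2+b\xi_3)t\bigr)\Bigr).$$
By (2), this vanishes when $\xi_3=0$ and has modulus $q$ otherwise. So each $f_{b,d}$ has spectrum $Y\setminus\langle e_3\rangle^0$. These functions account for the slabs.

*The quadric $\mathcal Q$.* Slicing by the value $c$ of $x_2$ gives
$$\mathcal Q=\bigsqcup_{c}(ce_2+\Pi_c)=\langle e_2\rangle\ \sqcup\ \bigsqcup_c\bigl(ce_2+(\Pi_c\setminus\{0\})\bigr).$$
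The indicator of $\langle e_2\rangle$ has transform $q\,\mathbf 1_{\langle e_2\rangle^0}$. It accounts for the flat.

For $\{L,L'\}\in\mathcal P_c$, put
$$g=\mathbf 1_{ce_2+L}-\mathbf 1_{ce_2+L'}.$$
Its support is $ce_2+((L\cup L')\setminus\{0\})$. As the pair runs through $\mathcal P_c$, these supports partition $ce_2+(\Pi_c\setminus\{0\})$. Moreover,
$$\hat g(\xi)=q\,\psi(c\xi_2)\bigl(\mathbf 1_{L^0}(\xi)-\mathbf 1_{L'^0}(\xi)\bigr).$$
This has modulus $q$ on the underlying set of $[L^0,L'^0]$ and vanishes elsewhere. These functions account for the crosses. ∎

Within its plane, $f_{b,d}$ vanishes exactly on a parabola. This is the "Gauss sum" formally dual set of Cohn, Kumar, Reiher and Schürmann [4]. The construction works because these parabolas fit together into a ruled quadric, which can then be covered by lines.

### 3.3 Columns

Fix a 2-space $Z\subset V^*$. The 3-spaces and 4-spaces containing $Z$ are the points and lines of the projective space $\mathbb P(V^*/Z)$. There are $q^3+q^2+q+1$ points. Each line has $q+1$ points, and each point lies on $q^2+q+1$ lines.

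For symbols built from subspaces containing $Z$, we say that:

- $[A]$ *occupies* the point $A$;
- $[A,B]$ occupies the two points $A$ and $B$;
- $[Y;A]$ occupies the $q$ points of the line $Y$ other than $A$.

Let $\varepsilon\in\{-1,0,1\}$. A *column of type $\varepsilon$ over $Z$* is a sum of such symbols that occupies every point exactly once and has exactly one flat and $q^2+2\varepsilon$ slabs. By counting points, it has $h-\varepsilon q$ crosses. All of them have core $Z$. A *column* is a column of any of the three types over any $Z$.

**Lemma 7.** *The underlying sets of the symbols in a column partition $V^*$.*

*Proof.* The space $V^*$ is the disjoint union of $Z$ and the sets $A\setminus Z$, where $A$ runs over the points. The underlying set of a cross or slab is the union of the sets $A\setminus Z$ over the points it occupies. The underlying set of the unique flat $[A]$ is $Z\cup(A\setminus Z)$. ∎

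Columns of all three types exist over every $Z$. Choose a point $O$ and any $j=q^2+2\varepsilon$ lines $Y$ through it, and take the slabs $[Y;O]$. The unoccupied points are $O$ and the other points of the unchosen lines through $O$. Their number is
$$1+q(q^2+q+1-j),$$
which is odd because $j$ is odd. Use any one of them for the flat, and pair the rest arbitrarily into crosses. We call the result a *star at $O$*.

The group $\Gamma$ maps rows to rows, and it maps columns to columns of the same type.

## 4. Matching rows with columns

A *balanced system of size $n$* consists of rows $R_1,\dots,R_n$ and columns $C_1,\dots,C_n$, with repetitions allowed, such that
$$R_1+\dots+R_n=C_1+\dots+C_n\quad\text{in }\mathcal M.$$

**Lemma 8.** *A balanced system of size $n$ yields an $n$-square over $V$.*

*Proof.* Match the occurrences of each symbol in the rows bijectively with its occurrences in the columns. Assign tiles to the occurrences in each row by Lemma 6. Let $\varphi_{ij}$ be the sum of the tiles of $R_i$ whose occurrences are matched into $C_j$.

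The tiles from a fixed $R_i$ have supports partitioning $V$. By Lemma 7, the tiles matched into a fixed $C_j$ have spectra partitioning $V^*$. Hence each $\varphi_{ij}$ is a tile, and $(\varphi_{ij})$ is an $n$-square. ∎

Averaging over $\Gamma$ gives a balanced system of size $|\Gamma|$, but Lemma 3 needs a size that is a power of $2$. We therefore first solve the matching problem with integer coefficients of either sign, and then use averaging to remove the negative coefficients. This strategy goes back to the work of Graver and Jurkat [8] and of Wilson [20] on designs.

### 4.1 A signed solution

A *move* is a difference of two rows or a difference of two columns. For $X\in\mathcal M$, let $\|X\|$ be the least number of moves with sum $X$, or $\infty$ if there is no such expression. Then
$$\|-X\|=\|X\|,\qquad\|X+X'\|\le\|X\|+\|X'\|.$$
All implied constants below are absolute.

**Lemma 9.** *If $X$ and $X'$ are symbols of the same kind, then $\|X-X'\|=O(q^2)$.*

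*Proof.* Call two $d$-spaces *adjacent* if they meet in dimension $d-1$. Any two $d$-spaces of $V^*$ are joined by a chain of at most $\min(d,6-d)$ adjacencies.

**Step 1: flats.** Let $A,A'$ be adjacent 3-spaces, and put $Y=A+A'$. Let $W\subset V$ be the annihilator of $Y$, and choose a complement $U$ of $W$. Then $A=\langle v\rangle^0$ and $A'=\langle v'\rangle^0$ for independent vectors $v,v'\in U$.

Choose a linear form on $U$ equal to $1$ at both $v$ and $v'$, and let $e_1,e_3,e_4$ be a basis of its kernel. Form the rows (3) with $e_2=v$ and with $e_2=v'$, using the same pairings $\mathcal P_c$. They differ by $[A]-[A']$. Chaining adjacencies gives
$$\|[A]-[A']\|\le3\quad\text{for any two flats.}\tag{4}$$

**Step 2: crosses with the same core.** Let $A,B,B'$ be distinct points of $\mathbb P(V^*/Z)$. Take a star of type $0$ at $A$ whose $q^2$ chosen lines avoid $B$ and $B'$. This is possible because at most two lines are excluded. Choose its flat to be $[B']$ and one of its crosses to be $[A,B]$.

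Replacing $[A,B]+[B']$ by $[A,B']+[B]$ gives another column. By (4), $\|[A,B]-[A,B']\|\le4$. Any pair of points can be changed into any other by at most two replacements of a single point. Therefore
$$\|X-X'\|\le8\quad\text{for crosses $X,X'$ with the same core.}\tag{5}$$

**Step 3: slabs.** Let $A,A'$ be distinct 3-spaces in a 4-space $Y$. Over $Z=A\cap A'$, take a star at $A$ that contains $[Y;A]$ and has flat $[A]$. Both $[Y;A]+[A]$ and $[Y;A']+[A']$ occupy exactly the line $Y$. So replacing the first sum by the second gives another column. By (4),
$$\|[Y;A]-[Y;A']\|\le4.\tag{6}$$

Next let $Y,Y'$ be adjacent 4-spaces. Put $A=Y\cap Y'$, and choose a 2-space $Z\subset A$. Over $Z$, take two stars of type $0$ at $A$, both with flat $[A]$. Let them share $q^2-1$ chosen lines, the remaining chosen line being $Y$ in one and $Y'$ in the other. Each has $h$ crosses, all with core $Z$. By (5),
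$$\|[Y;A]-[Y';A]\|\le1+8h.$$
Combining this with (6) along a chain of 4-spaces gives
$$\|S-S'\|=O(q^2)\quad\text{for any two slabs }S,S'.\tag{7}$$

**Step 4: arbitrary crosses.** By (5) and chaining, it suffices to treat crosses $X,X'$ whose cores $Z,Z'$ are adjacent. We bound two coprime multiples of $X-X'$, one using columns and one using rows.

Fix a slab $S$. Over $Z$, take stars of types $0$ and $1$ with the same flat and with $q^2$ slabs in common. The first has $q$ more crosses and two fewer slabs than the second. In their difference, replace each of the $O(q^2)$ crosses by $X$ using (5), and replace the two remaining slabs by $S$ using (7). This gives $\|qX-2S\|=O(q^2)$. The same argument applies over $Z'$, so
$$\|q(X-X')\|=O(q^2).\tag{8}$$

Now choose a 4-space $Y\supset Z+Z'$, and choose $W$ and $U$ for $Y$ as in Step 1. Then $Z=\Pi^0$ and $Z'=\Pi'^0$ for 2-spaces $\Pi,\Pi'\subset U$ that meet in dimension one. Choose a basis of $U$ with
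$$\Pi=\langle e_3,e_4\rangle,\qquad\Pi'=\langle e_1,e_4\rangle.$$

There are $q+1$ two-dimensional spaces between $\langle e_4\rangle$ and $\langle e_1,e_3,e_4\rangle$. For the ordered basis $(e_1,e_2,e_3,e_4)$, the spaces $\Pi_c$ in (3) are all of these except $\Pi$. For the ordered basis $(e_3,e_2,e_1,e_4)$, they are all of these except $\Pi'$.

Form a row from each basis, using the same pairings in the $q-1$ common spaces. The flats agree. The first row minus the second is
$$q^2\bigl([Y;\langle e_3\rangle^0]-[Y;\langle e_1\rangle^0]\bigr)+\Sigma'-\Sigma,$$
where $\Sigma$ and $\Sigma'$ are sums of $(q+1)/2$ crosses with cores $Z$ and $Z'$ respectively. By (5) and (6),
$$\Bigl\|\tfrac{q+1}2(X-X')\Bigr\|\le1+4q^2+8(q+1).\tag{9}$$

Since $2\cdot\frac{q+1}2-q=1$, the bounds (8) and (9) give $\|X-X'\|=O(q^2)$. ∎

### 4.2 Removing the negative coefficients

**Lemma 10.** *Every row, and every column, belongs to a balanced system of size at most $2|\Gamma|$.*

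*Proof.* Since $\Gamma$ is transitive on each kind of symbol, the sum $\sum_{\gamma\in\Gamma}\gamma X$ depends only on the numbers of flats, slabs and crosses in $X\in\mathcal M$.

For any row $R$ and any column $C$ of type $0$, these numbers are $(1,q^2,h)$. Thus the lists $(\gamma R)_{\gamma\in\Gamma}$ and $(\gamma C)_{\gamma\in\Gamma}$ form a balanced system containing $R$ and $C$.

If $C^+$ and $C^-$ are any columns of types $1$ and $-1$, then $C^++C^-$ has the same numbers as $2R$. Thus two copies of $(\gamma R)_{\gamma\in\Gamma}$, together with $(\gamma C^+)_{\gamma\in\Gamma}$ and $(\gamma C^-)_{\gamma\in\Gamma}$, form a balanced system containing $C^+$ and $C^-$. ∎

*Proof of Theorem 5.* Fix a row $R$ and a column $C$ of type $0$. They have equally many symbols of each kind, and $O(q^2)$ symbols in all. Lemma 9 gives $\|R-C\|=O(q^4)$. Hence there are rows $R_i,R_i'$ and columns $C_j,C_j'$ such that
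$$R+\sum_{i=1}^r(R_i'-R_i)=C+\sum_{j=1}^s(C_j'-C_j),\qquad 1\le r+s=O(q^4).\tag{10}$$

Apply Lemma 10 to each of $R_1,\dots,R_r,C_1,\dots,C_s$, and concatenate the resulting systems. We obtain a balanced system containing all these rows and columns with their multiplicities. Since $|\Gamma|<q^{36}$, its size $m$ satisfies
$$m\le2|\Gamma|(r+s)=O(q^{40}).$$

In this system, replace each designated $R_i$ by $R_i'$ and each designated $C_j$ by $C_j'$. Then append the row $R$ and the column $C$. By (10), the result is a balanced system of size $m+1$.

Let $n\ge m^2$, and write $n=km+\ell$ with $0\le\ell<m$. Then $k\ge m>\ell$ and
$$n=(k-\ell)\,m+\ell\,(m+1).$$
Concatenating copies of our two systems therefore gives a balanced system of size $n$. Lemma 8 turns it into an $n$-square. Since $m^2=O(q^{80})$, the theorem follows. ∎

## 5. Proofs of the main results

*Proof of Theorem 1.* Take $c_0\ge1$ as in Theorem 5, and put $n=2^a$. Each $\mathbb F_{q_i}^6$ has an $n$-square. By Lemma 4, so does $H=\prod_i\mathbb F_{q_i}^6$. By Lemma 3, the group $E\times H$ carries a perfect function. Its order is
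$$4^a(q_1\cdots q_t)^6=4\bigl(2^{a-1}(q_1\cdots q_t)^3\bigr)^2,$$
so it contains an HDS with the stated value of $N$. ∎

The theorem also holds for $t=0$, since the identity matrix is an $n$-square over the trivial group.

*Proof of Corollary 2.* Let $r$ be the product of the primes $p\ge5$ that divide $u$ to an odd power. Each of these powers is at least $3$. Hence $u=3^bw^2r^3$ for some $b\ge0$ and some odd $w$. Write $w=p_1\cdots p_s$ as a product of primes.

By Theorem 1 and Theorem A respectively, the groups
$$G_1=\mathbb Z_2^{2a}\times\prod_{p\mid r}\mathbb Z_p^6,\qquad G_2=\mathbb Z_2^2\times\mathbb Z_3^{2b}\times\prod_{i=1}^s\mathbb Z_{p_i}^4$$
carry perfect functions. Their tensor product is a perfect function on $G_1\times G_2$, which has order $4(2^au)^2$. This gives an abelian HDS with $N=2^au$.

Finally, let $d$ be odd and square-free, and take $u=d^3$. The square-free part of $2^au$ is $d$ when $a$ is even and $2d$ when $a$ is odd. ∎
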